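# Representation dimension is bounded by Loewy length but not by global dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Artin algebra of Loewy length $n\ge 3$ has representation dimension at most $(n-1)^2+1$. We construct algebras of Loewy length $n$ and representation dimension at least $2n-1$. In particular, the largest representation dimension of an algebra with radical cube zero is exactly five. We also construct algebras of global dimension at most three and arbitrarily large representation dimension. Each of these is derived equivalent to an algebra of representation dimension at most five.

## 1. Introduction

The *representation dimension* $\operatorname{repdim}A$ of an Artin algebra $A$ is the least global dimension of $\operatorname{End}_A(M)$, where $M$ runs through the generator-cogenerators [A]. We determine whether it can be bounded in terms of the Loewy length $\mathrm{LL}(A)$, and whether it can be bounded in terms of the global dimension. Write $J$ for the radical of $A$ and $D$ for the standard duality.

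### Previous results

Auslander [A] proved that $\operatorname{repdim}A\le \mathrm{LL}(A)$ for self-injective $A$. He also proved that $\operatorname{repdim}A\le3$ if $A$ is hereditary, if $J^2=0$, or if $J^n=0$ and $A/J^{n-1}$ is representation-finite; see [Ri, §5]. The bound $3$ was recently obtained for all tame algebras [CCWX]. Xi [X] bounded $\operatorname{repdim}A$ by $2\operatorname{gldim}A+1$ under the hypothesis $\operatorname{Hom}_A(DA,A)=0$. For arbitrary $A$, Iyama [I] proved finiteness, with a bound depending on the composition length of $A\oplus DA$.

As for lower bounds, Rouquier [Ro] showed that exterior algebras satisfy $\operatorname{repdim}=\mathrm{LL}$. Building on Krause and Kussin [KK], Oppermann [O1, O2] showed that Beilinson algebras satisfy $\operatorname{repdim}=\mathrm{LL}+1=\operatorname{gldim}+2$.

Ringel's survey [Ri] records that $\operatorname{repdim}A\le \mathrm{LL}(A)+1$ is known for some algebras. It also raises the question whether Oppermann's lower bound $\operatorname{repdim}A\ge\operatorname{Odim}A+2$ for non-semisimple $A$ is always an equality.

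To my knowledge, no bound in terms of Loewy length alone was known, even for $J^3=0$. Nor was any algebra known to violate $\operatorname{repdim}\le\mathrm{LL}+1$ or $\operatorname{repdim}\le\operatorname{gldim}+2$.

### New results

**Theorem A.** *Let $A$ be an Artin algebra with $J^n=0$. If $1\le s<n$ and $\operatorname{repdim}(A/J^s)\le 3$, then*
$$\operatorname{repdim}A\le (n-s+1)^2+1 .$$
*In particular, every Artin algebra of Loewy length $n\ge3$ satisfies $\operatorname{repdim}A\le(n-1)^2+1$.*

The last assertion is the case $s=2$, where the hypothesis holds by Auslander's theorem. In the next two theorems, $k$ is any field.

**Theorem B.** *For every $n\ge2$ there is a finite-dimensional $k$-algebra of Loewy length $n$ and representation dimension at least $2n-1$.*

Thus the inequality $\operatorname{repdim}\le \mathrm{LL}+1$ fails in every Loewy length at least three. In Loewy length three the two theorems meet.

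**Corollary.** *Every Artin algebra with $J^3=0$ has representation dimension at most $5$, and the value $5$ is attained.*

**Theorem C.** *For every $d\ge3$ there are derived equivalent finite-dimensional $k$-algebras $A$ and $A'$ such that*
$$\operatorname{gldim}A\le3,\qquad \operatorname{repdim}A\ge d,\qquad \operatorname{repdim}A'\le5 .$$

Oppermann dimension $m$ requires, by definition, a nonzero group $\operatorname{Ext}^m_A$. Hence $\operatorname{Odim}A\le\operatorname{gldim}A$, and Theorem C answers Ringel's question negatively, with an arbitrarily large gap. More generally, no invariant bounded in terms of global dimension can bound representation dimension from above. This applies to the weak resolution dimension and to the dimension of the bounded derived category.

### Method

The proof of the upper bound has a parallel in an idea that Wang and Xi [WX] used for finitistic dimension. A syzygy need not belong to a well-understood category, but a canonical submodule of it may, leaving a quotient killed by a smaller power of the radical. They use submodules $IX$, where $I$ is an ideal. We use traces of a descending chain of subcategories, and arrange that each relative syzygy either improves the submodule or shortens the quotient. This proves Theorem A.

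For the lower bounds, we turn some of the projective modules of a given algebra into injective modules over a new algebra. Every generator-cogenerator of the new algebra must contain both kinds. For Theorem C we apply this to the matrix subalgebra of [WX, §3], with the radical replaced by another ideal.

### Conventions

Modules are finitely generated left modules unless stated otherwise. Maps and paths are composed from right to left. Subcategories are full and closed under isomorphisms, finite sums and summands. We put $\operatorname{soc}^iX=\{x\in X:J^ix=0\}$.

The *trace* of a subcategory $\mathcal X$ in $X$ is the sum of the images of all maps from objects of $\mathcal X$ to $X$. It is the image of a single such map.

A map $Y\to X$ is *$\mathcal X$-epic* if every map from an object of $\mathcal X$ to $X$ factors through it. If also $Y\in\mathcal X$, it is a *right $\mathcal X$-approximation*. Left approximations are defined dually. Projecting a left approximation onto a suitable summand of its target gives a *minimal* one $\rho$, meaning that $h\rho=\rho$ forces $h$ to be invertible [ARS, I.2].

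We use the following standard criterion; see [Ri, 4.3].

**Auslander's lemma.** *Let $r\ge0$. Then $\operatorname{repdim}A\le r+2$ if and only if there is a generator-cogenerator $M$ such that every module $X$ has an exact sequence*
$$0\to M_r\to\dots\to M_0\to X\to0,\qquad M_j\in\operatorname{add}M,$$
*which remains exact under $\operatorname{Hom}_A(M,-)$.*

## 2. Proof of Theorem A

### 2.1. A chain of subcategories

Choose a generator-cogenerator $G$ for $A/J^s$ satisfying Auslander's lemma with $r=1$. For $s\le i\le n$ put
$$\mathcal C_i=\operatorname{add}\Big(G\oplus\bigoplus_{s<j\le i}D(A/J^j)\Big),\qquad \mathcal C=\mathcal C_n .$$
Note that $DA\in\mathcal C$. Let $t_iX$ be the trace of $\mathcal C_i$ in $X$. Since $A/J^s\in\mathcal C_s$, we have
$$\operatorname{soc}^sX=t_sX\subseteq t_iX\subseteq\operatorname{soc}^iX.$$
Since $D(A/J^j)=\operatorname{soc}^jDA$, we also have $t_iC=\operatorname{soc}^iC\in\mathcal C_i$ for all $C\in\mathcal C$.

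Define
$$\mathcal U_s=\operatorname{mod}A,\qquad \mathcal U_i=\{X:t_iX\in\mathcal C_i\}\quad(s<i\le n),\qquad \mathcal U_{n+1}=\mathcal C .$$
The preceding remarks and the identity $t_it_{i+1}=t_i$ give $\mathcal U_s\supseteq\mathcal U_{s+1}\supseteq\dots\supseteq\mathcal U_{n+1}$.

We need two observations.

**(a)** *The functor $\operatorname{Hom}(-,X)|_{\mathcal C_i}$ is projective if and only if $t_iX\in\mathcal C_i$.*

If $t_iX\in\mathcal C_i$, it represents the functor. Conversely, suppose that $C\in\mathcal C_i$ and that $C\to X$ induces an isomorphism of functors on $\mathcal C_i$. Its image is $t_iX$. Its kernel receives no nonzero map from $A/J^s$, so is zero.

**(b)** *Let $s\le i<n$, and let $I\in\mathcal C_{i+1}$ be indecomposable and not in $\mathcal C_i$. Every non-injective map $I\to X$ has image in $\operatorname{soc}^iX$. The simple contravariant functor $S_I$ on $\mathcal C_{i+1}$ has projective dimension at most one.*

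Indeed, $I$ is an indecomposable injective $A/J^{i+1}$-module of Loewy length $i+1$. A non-injective map kills its simple socle $J^iI$, which proves the first assertion. An injective map from $I$ to an $A/J^{i+1}$-module splits. Applying these facts to all such indecomposables, we see that a map from an indecomposable object of $\mathcal C_{i+1}$ to $I$ is a non-isomorphism exactly when its image lies in $\operatorname{soc}^iI$. Thus
$$0\to\operatorname{Hom}(-,\operatorname{soc}^iI)\to\operatorname{Hom}(-,I)\to S_I\to0$$
is a projective resolution.

**Lemma 1.** *Let $s\le i\le n$, $X\in\mathcal U_i$ and $Y\in\mathcal U_{i+1}$. The kernel $K$ of any $\mathcal C$-epic map $Y\to X$ belongs to $\mathcal U_{i+1}$.*

*Proof.* On $\mathcal C$ we have an exact sequence
$$0\to\operatorname{Hom}(-,K)\to\operatorname{Hom}(-,Y)\to\operatorname{Hom}(-,X)\to0.\tag{1}$$

*Case $i=s$.* Restrict (1) to $\mathcal C_s$. The middle term is projective because $t_sY=t_st_{s+1}Y\in\mathcal C_s$. The last term equals $\operatorname{Hom}(-,\operatorname{soc}^sX)$ and has projective dimension at most one, by the choice of $G$. So $\operatorname{soc}^sK\in\mathcal C_s$ by (a).

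Write $\operatorname{soc}^{s+1}K=I\oplus K'$, where $I$ is injective over $A/J^{s+1}$ and $K'$ has no nonzero injective summand over that algebra. By (b), $t_{s+1}K=I\oplus\operatorname{soc}^sK'$. This belongs to $\mathcal C_{s+1}$, since $\operatorname{soc}^sK'$ is a summand of $\operatorname{soc}^sK$.

*Case $s<i<n$.* Restrict (1) to $\mathcal C_{i+1}$. The middle term is projective. The last term has the projective subfunctor $\operatorname{Hom}(-,t_iX)$. The quotient by this subfunctor vanishes on $\mathcal C_i$, so its composition factors are of the form $S_I$ in (b). Hence the last term has projective dimension at most one, and the first term is projective. Now apply (a).

*Case $i=n$.* Here $Y\in\mathcal C$, so the map lands in $t_nX\in\mathcal C$. Being $\mathcal C$-epic, $Y\to t_nX$ is a split epimorphism. Hence $K\in\mathcal C$. ∎

### 2.2. Refining the chain

For $s\le i\le n$, let $q_iX$ be the trace of $\mathcal U_{i+1}$ in $X$. For $0\le m\le n-s$ put
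$$\mathcal Y_{i,m}=\{X\in\mathcal U_i: J^mX\subseteq q_iX\}.$$
For every $X$ we have $J^{n-s}X\subseteq\operatorname{soc}^sX\subseteq t_nX\subseteq q_iX$. Therefore
$$\mathcal U_i=\mathcal Y_{i,n-s}\supseteq\dots\supseteq\mathcal Y_{i,0}\supseteq\mathcal U_{i+1},\qquad\mathcal Y_{n,0}=\mathcal C.\tag{2}$$

**Lemma 2.** *Let $\varphi:Y\to X$ be $\mathcal C$-epic with kernel $K$, where $X,Y\in\mathcal U_i$ and $s\le i\le n$. Then $K\in\mathcal U_i$ and*
$$q_iK=K\cap q_iY.$$
*In particular, $Y\in\mathcal Y_{i,m}$ implies $K\in\mathcal Y_{i,m}$.*

*Proof.* The first assertion is trivial for $i=s$. Otherwise it is Lemma 1 with index $i-1$.

Clearly $q_iK\subseteq K\cap q_iY$. Let $y\in K\cap q_iY$, and write $y=g(u)$ with $g:U\to Y$ and $U\in\mathcal U_{i+1}$. After adding a right $\mathcal C$-approximation of $Y$ to $g$, we may assume that $g$ is $\mathcal C$-epic. Then $\varphi g$ is $\mathcal C$-epic, so $\ker(\varphi g)\in\mathcal U_{i+1}$ by Lemma 1. This kernel contains $u$, and $g$ maps it into $K$. Hence $y\in q_iK$. ∎

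**Lemma 3.** *For $s\le i\le n+1$, every module $X$ has a left $\mathcal U_i$-approximation $u:X\to X^+$ with $X^+=u(X)+t_nX^+$.*

*Proof.* For $i=s$ take the identity. For $i=n+1$ take a left $\mathcal C$-approximation.

Otherwise use induction on the length of $X/t_iX$. Push out the inclusion $t_iX\to X$ along a left $\mathcal C_i$-approximation $t_iX\to C$. This gives a map $X\to X'$ and an exact sequence
$$0\to C\to X'\to X/t_iX\to0 .$$
The module $X'$ is the sum of $C$ and the image of $X$. Any map $X\to U$ with $U\in\mathcal U_i$ sends $t_iX$ into $t_iU\in\mathcal C_i$, so it extends to $X'$.

We have $C\subseteq t_iX'$. If equality holds, take $X^+=X'$. If not, $X'/t_iX'$ is shorter than $X/t_iX$, and we compose $X\to X'$ with the approximation of $X'$ given by induction. ∎

**Lemma 4.** *Every projective module $P$ has a minimal left $\mathcal Y_{i,m}$-approximation $\rho:P\to R$, and $R=\rho(P)+q_iR$.*

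*Proof.* Choose a map $Q\to P$ with $Q$ projective and image $J^mP$. Push it out along a left $\mathcal U_{i+1}$-approximation $Q\to U$, obtaining $P\to P'$. Let $P'\to R$ be a left $\mathcal U_i$-approximation as in Lemma 3, and let $\rho:P\to R$ be the composite.

Both $t_nR$ and the image of $U$ lie in $q_iR$. Hence $R=\rho(P)+q_iR$ and $J^m\rho(P)\subseteq q_iR$. So $R\in\mathcal Y_{i,m}$.

Consider a map $P\to Y$ with $Y\in\mathcal Y_{i,m}$. The composite $Q\to Y$ has image in $q_iY$, which is a quotient of an object of $\mathcal U_{i+1}$. Since $Q$ is projective, the composite factors through that object, and hence through $Q\to U$. Thus $P\to Y$ extends to $P'$, and then to $R$.

So $\rho$ is a left approximation. Projecting onto a minimal summand preserves the stated equality. ∎

### 2.3. The generator-cogenerator

List the categories $\mathcal Y_{i,m}$ in the order given by (2):
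$$\operatorname{mod}A=\mathcal Y^0\supseteq\mathcal Y^1\supseteq\dots\supseteq\mathcal Y^r=\mathcal C,\qquad r=(n-s+1)^2-1 .$$
Let $\rho_j:A\to R_j$ be a minimal left $\mathcal Y^j$-approximation. Every object of $\mathcal Y^j$ is then generated by $R_j$. The minimal left $\mathcal Y^j$-approximation of any projective module has its target in $\operatorname{add}R_j$.

Choose $C$ with $\operatorname{add}C=\mathcal C$, and put
$$M=C\oplus R_0\oplus\dots\oplus R_r .$$
This is a generator-cogenerator, since $R_0\cong A$ and $DA\in\mathcal C$.

**Proposition 5.** *For $j<r$, every $X\in\mathcal Y^j$ has a surjective right $\operatorname{add}M$-approximation with kernel in $\mathcal Y^{j+1}$.*

*Proof.* Write $\mathcal Y^j=\mathcal Y_{i,m}$. Let $g:Z\to X$ be a right approximation by $\operatorname{add}(C\oplus R_{j+1}\oplus\dots\oplus R_r)$. Then $Z\in\mathcal Y^{j+1}$. By (2), $\mathcal U_{i+1}=\mathcal Y^l$ for some $l>j$. Its objects are generated by $R_l$, so
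$$q_iX\subseteq g(Z).\tag{3}$$

Take a projective cover $P\to X/g(Z)$ and lift it to $X$. Factor the lift as $h\rho$, where $\rho:P\to R$ is given by Lemma 4 and $h:R\to X$. The map
$$\varphi=(h,g):R\oplus Z\to X$$
is surjective and $\mathcal C$-epic. Its source lies in $\operatorname{add}M\cap\mathcal Y^j$. Put $K=\ker\varphi$.

*Step 1: $K\in\mathcal Y^{j+1}$.* If $m=0$, then (3) gives $P=R=0$. In this case $\mathcal Y^{j+1}=\mathcal U_{i+1}$, and Lemma 1 applies.

Suppose $m>0$, so that $\mathcal Y^{j+1}=\mathcal Y_{i,m-1}$. Let $(x,z)\in K$, and write $x=\rho(p)+x'$ with $x'\in q_iR$. By (3),
$$h\rho(p)=-g(z)-h(x')\in g(Z).$$
Thus $p$ lies in the kernel of the projective cover, so $p\in JP$. It follows that $J^{m-1}x\subseteq J^mR+q_iR=q_iR$. Also $J^{m-1}z\subseteq q_iZ$. Lemma 2 now gives $K\in\mathcal U_i$ and
$$J^{m-1}K\subseteq K\cap q_i(R\oplus Z)=q_iK .$$

*Step 2: $\varphi$ is $\operatorname{add}M$-epic.* Maps from $C$ and from $R_l$ with $l>j$ factor through $g$. Let $\psi:R_l\to X$ with $l\le j$, and form the pullback
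$$F=\ker\big((\varphi,-\psi):R\oplus Z\oplus R_l\to X\big).$$
This is the kernel of a $\mathcal C$-epic map between objects of $\mathcal Y^l$. Hence $F\in\mathcal Y^l$ by Lemma 2.

The projection $\pi:F\to R_l$ is surjective, so $\rho_l$ lifts to a map $A\to F$. As $F\in\mathcal Y^l$, this lift has the form $\sigma\rho_l$ with $\sigma:R_l\to F$. Then $\pi\sigma\rho_l=\rho_l$, and minimality makes $\pi\sigma$ invertible. So $\pi$ splits, which means that $\psi$ factors through $\varphi$. ∎

Starting from any module and applying Proposition 5 $r$ times, we reach a kernel in $\mathcal C\subseteq\operatorname{add}M$. Auslander's lemma gives $\operatorname{repdim}A\le r+2=(n-s+1)^2+1$. This proves Theorem A. ∎

## 3. Two tools for lower bounds

From now on algebras are finite-dimensional over $k$.

### 3.1. Point modules

For an object $W$ of a triangulated category, let $\langle W\rangle_1$ consist of the summands of finite sums of shifts of $W$. Let $\langle W\rangle_{l+1}$ consist of the summands of objects $X$ admitting a triangle $X'\to X\to X''\to X'[1]$ with $X'\in\langle W\rangle_1$ and $X''\in\langle W\rangle_l$. A module with an exact resolution of length $r$ by modules in $\operatorname{add}W$ belongs to $\langle W\rangle_{r+1}$ in the derived category.

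Fix $d\ge1$. Let $V_j$ be the space of forms of degree $j$ in $k[X_0,\dots,X_d]$, with $V_j=0$ for $j<0$. The *Beilinson algebra* $\Lambda=\Lambda_d$ has primitive idempotents $e_0,\dots,e_d$, with $e_j\Lambda e_i=V_{j-i}$ and multiplication of polynomials as product. It equals $\operatorname{End}(\mathcal T)^{\mathrm{op}}$ for the bundle $\mathcal T=\bigoplus_{i=0}^d\mathcal O(-i)$ on $\mathbb P^d$. Beilinson's theorem [B] says that
$$\mathbf R\!\operatorname{Hom}(\mathcal T,-):\mathsf D^b(\operatorname{coh}\mathbb P^d)\to \mathsf D^b(\operatorname{mod}\Lambda)$$
is an equivalence.

Let $x$ be a closed point of the chart $X_0=1$, with residue field $\kappa(x)$. Its skyscraper sheaf corresponds to the module $L_x$ with $e_iL_x=\kappa(x)$ for all $i$, on which a form $p$ acts by $p(x)$. We have $\operatorname{Hom}_\Lambda(L_x,\Lambda)=0$, because $\mathcal T$ is torsion-free.

The following argument is due to Rouquier and Krause–Kussin [Ro, KK].

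**Lemma 6.** *For every $W\in \mathsf D^b(\operatorname{mod}\Lambda_d)$ there is an $x$ with $L_x\notin\langle W\rangle_d$.*

*Proof.* Regard $W$ as a complex of sheaves. Choose a closed point $x$ of the chart at which all its cohomology sheaves are locally free. Over the regular local ring $O=\mathcal O_{\mathbb P^d,x}$, the stalk of $W$ is isomorphic in the derived category to a sum of shifts of free modules. So $L_x\in\langle W\rangle_d$ would imply $\kappa(x)\in\langle O\rangle_d$.

Call a map a *ghost* if it is zero on cohomology. A ghost starting in $\langle O\rangle_1$ is zero. By induction, a composite of $l$ ghosts starting in $\langle O\rangle_l$ is zero. But the connecting maps of a minimal free resolution,
$$\kappa(x)\to\Omega\kappa(x)[1]\to\dots\to\Omega^d\kappa(x)[d],$$
are $d$ ghosts, and their composite is nonzero because $\operatorname{pd}_O\kappa(x)=d$. ∎

### 3.2. Turning projectives into injectives

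Let $E$ be an algebra with an idempotent $e$. Put $f=1-e$ and $N=eEf$, and define
$$A(E,e)=\begin{pmatrix}eEe&0\\ DN&fEf\end{pmatrix}.$$
A module over $A=A(E,e)$ consists of an $eEe$-module $X$, an $fEf$-module $Y$, and an $fEf$-linear map $\mu:DN\otimes_{eEe}X\to Y$.

Put $Z=DY$. The formula $\xi(\langle x,z\rangle)=z(\mu(\xi\otimes x))$, for $\xi\in DN$, gives the following equivalent description, a form of the Chu construction.

* An object is a left $eEe$-module $X$ and a right $fEf$-module $Z$, together with a bimodule map $\langle\ ,\ \rangle:X\otimes_kZ\to N$.
* A morphism $(X,Z)\to(X',Z')$ is a pair of module maps $\alpha:X\to X'$ and $\beta:Z'\to Z$ with $\langle\alpha x,z'\rangle=\langle x,\beta z'\rangle$.

Define a functor $\theta:\operatorname{mod}E\to\operatorname{mod}A$ by
$$\theta L=\big(eL,\ \operatorname{Hom}_E(L,Ef)\big),\qquad\langle x,z\rangle=z(x).$$
Then $\theta(Ee)=(eEe,N)$ and $\theta(Ef)=(N,fEf)$, both paired by multiplication. A morphism out of $\theta(Ee)$ is freely determined by $\alpha(e)$, and a morphism into $\theta(Ef)$ by $\beta(f)$. Thus
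$$\operatorname{Hom}_A(\theta(Ee),(X,Z))\cong X,\qquad \operatorname{Hom}_A((X,Z),\theta(Ef))\cong Z.\tag{4}$$
Hence $\theta(Ee)$ is projective and $\theta(Ef)$ is injective.

By functoriality $\theta E$ is an $A$-$E$-bimodule. We obtain a left exact functor and a natural $E$-linear map
$$\Phi=\operatorname{Hom}_A(\theta E,-):\operatorname{mod}A\to\operatorname{mod}E,\qquad \eta_L:L=\operatorname{Hom}_E(E,L)\to\Phi\theta L .$$
By (4), $\eta_L$ is always bijective on the $e$-component, and $\eta_{Ef}$ is bijective. Writing out the $f$-component gives the following criterion.

**(∗)** *The map $\eta_L$ is bijective if and only if every pair of module maps*
$$\alpha:N\to eL,\qquad\beta:\operatorname{Hom}_E(L,Ef)\to fEf$$
*satisfying $z(\alpha(u))=u\beta(z)$ for all $u,z$ has the form $\alpha(u)=uy$, $\beta(z)=z(y)$ for a unique $y\in fL$.*

**Lemma 7.** *Suppose $\operatorname{repdim}A(E,e)\le r+2$, where $r\ge0$. Then there is an $E$-module $W$ such that every module $\Phi X$ has an exact resolution of length at most $r$ by modules in $\operatorname{add}W$.*

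*Proof.* Take $M$ from Auslander's lemma. Since $\theta E\in\operatorname{add}(A\oplus DA)\subseteq\operatorname{add}M$, the resolutions in that lemma remain exact under $\Phi$. Put $W=\Phi M$. ∎

## 4. Proof of Theorem B

Put $d=2n-3$ and $\Lambda=\Lambda_d$, and let
$$f=\sum_{i=n-2}^{d-2}e_i,\qquad e=1-f,\qquad A=A(\Lambda,e).$$
The idempotent $f$ involves $n-2$ vertices. The idempotent $e$ involves the first $n-2$ vertices and the last two, $d-1$ and $d$. For $n=2$ we have $f=0$, and $A$ is the Kronecker algebra.

**Loewy length.** Let $J_e$ and $J_f$ be the radicals of $e\Lambda e$ and $f\Lambda f$. Then $J_e^n=0\ne J_e^{n-1}$ and $J_f^{n-2}=0$. The left module $N=e\Lambda f$ is supported at $d-1$ and $d$, so $(DN)J_e^2=0$. The lower left entry of $(\operatorname{rad}A)^n$ is
$$\sum_{a+b=n-1}J_f^a\,(DN)\,J_e^b .$$
A nonzero term would need $a\le n-3$ and $b\le1$, which is impossible. Hence $\mathrm{LL}(A)=n$.

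**Every $L_x$ lies in the image of $\Phi$.** We check (∗). Since $\operatorname{Hom}_\Lambda(L_x,\Lambda f)=0$, we must show that
$$e_iL_x\to\operatorname{Hom}_{e\Lambda e}(e\Lambda e_i,eL_x)$$
is bijective for $n-2\le i\le d-2$.

Put $a=d-1-i\ge1$. Then $e\Lambda e_i=V_a\oplus V_{a+1}$. A homomorphism to $eL_x$ is a pair of $k$-linear maps $\alpha_1:V_a\to\kappa(x)$ and $\alpha_2:V_{a+1}\to\kappa(x)$ such that
$$\alpha_2(vp)=v(x)\alpha_1(p)\qquad(v\in V_1,\ p\in V_a).$$
For $v\in V_1$ and $p\in V_{a-1}$ this gives
$$\alpha_1(vp)=\alpha_2(X_0vp)=v(x)\alpha_1(X_0p).$$
Replacing the variables of a monomial by $X_0$ one at a time, we get $\alpha_1(p)=p(x)y$ for all $p\in V_a$, where $y=\alpha_1(X_0^a)$. Then also $\alpha_2(p)=p(x)y$ for all $p\in V_{a+1}$. The element $y$ is unique, so $L_x\cong\Phi\theta L_x$.

**Conclusion.** Suppose $\operatorname{repdim}A\le d+1$. Lemma 7 with $r=d-1$ gives a module $W$ with $L_x\in\langle W\rangle_d$ for every $x$. This contradicts Lemma 6. Hence $\operatorname{repdim}A\ge d+2=2n-1$. ∎

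For $n=3$, the algebra has four simple modules and dimension $52$. By Theorem A, its representation dimension is exactly $5$.

## 5. Proof of Theorem C

The quiver of $\Lambda=\Lambda_d$ has vertices $0,\dots,d$ and $d+1$ arrows from $i$ to $i+1$ for each $i<d$. Add a source $\sigma$, a sink $\tau$, and arrows
$$a_i:\sigma\to i,\qquad b_i:i\to\tau\qquad(0\le i\le d).$$
Let $H$ be the path algebra of the enlarged quiver. It is finite-dimensional and hereditary. Let $\mathfrak a$ be the kernel of the natural surjection $H\to\Lambda$ that kills the new vertices and arrows. The ideal $\mathfrak a$ is projective on both sides. It contains $\varepsilon=e_\sigma+e_\tau$ and all $a_i,b_i$. Put
$$E=\begin{pmatrix}H&\mathfrak a\\H&H\end{pmatrix}\subseteq M_2(H),\qquad A=\begin{pmatrix}H&0\\D\mathfrak a&H\end{pmatrix},\qquad A'=\begin{pmatrix}H&0\\ \mathfrak a&H\end{pmatrix}.$$
Let $e$ and $f$ be the first and second diagonal idempotents of $E$. Then $A=A(E,e)$.

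### 5.1. The global dimension of $A$

Write $A$-modules as columns $(X,Y)$. A submodule of a projective $A$-module has $X$ projective over $H$. It is therefore a quotient of the projective module $(X,D\mathfrak a\otimes_HX)\oplus(0,P)$, where $P\to Y$ is a projective cover. The kernel has the form $(0,Y')$, so has projective dimension at most one. Thus first syzygies have projective dimension at most two, and $\operatorname{gldim}A\le3$.

### 5.2. The representation dimension of $A$

**Lemma 8.** *The map $\eta_Q$ is bijective for every projective $E$-module $Q$.*

*Proof.* It remains to treat $Q=Ee$. By (∗), we must prove the following statement. Suppose that $\alpha:\mathfrak a\to H$ is left $H$-linear, that $\beta:\mathfrak a\to H$ is right $H$-linear, and that
$$\alpha(u)v=u\beta(v)\qquad(u,v\in\mathfrak a).\tag{5}$$
Then there is a unique $h\in H$ with $\alpha(u)=uh$ and $\beta(v)=hv$.

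Right multiplication by $a_i$ is injective on $He_i$. So an element $h\in H$ with $h\varepsilon=0$ and $ha_i=0$ for all $i$ is zero. This proves uniqueness. Symmetrically, using the arrows $b_i$, the equation $\mathfrak ah=0$ implies $h=0$.

For existence, first subtract from $(\alpha,\beta)$ the pair associated with $h=\beta(\varepsilon)=\beta(\varepsilon)\varepsilon$. We may then assume $\beta(\varepsilon)=0$.

We claim that $\beta(a_i)\in Ha_i$, which is the span of the paths whose first arrow is $a_i$. By (5), the elements $\varepsilon\beta(a_i)$ and $b_j\beta(a_i)$ lie in $Ha_i$. Since $\beta(a_i)\in He_\sigma$, every path occurring in $e_j\beta(a_i)$, for $0\le j\le d$, has positive length. Appending $b_j$ does not change its first arrow. Hence $e_j\beta(a_i)\in Ha_i$ for all these $j$, and the claim follows.

Write $\beta(a_i)=h_ia_i$ with $h_i\in He_i$, and subtract the pair associated with $\sum_ih_i$. Now $\beta$ vanishes on $\varepsilon$ and on every $a_i$. By (5), $\alpha(u)\varepsilon=0$ and $\alpha(u)a_i=0$ for all $i$, so $\alpha=0$. Then (5) gives $\mathfrak a\beta(v)=0$, so $\beta=0$. ∎

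We have
$$EfE=\begin{pmatrix}\mathfrak a&\mathfrak a\\H&H\end{pmatrix},\qquad E/EfE\cong\Lambda.$$
As a right $E$-module, $EfE\cong(\mathfrak a\otimes_HfE)\oplus fE$, which belongs to $\operatorname{add}fE$. Thus $0\to EfE\to E\to\Lambda\to0$ is a projective resolution of the right $E$-module $\Lambda$. It follows that $\Lambda\otimes^{\mathbf L}_E-$ preserves bounded derived categories. For a $\Lambda$-module $L$ we have $fL=0$, so $EfE\otimes_EL=0$ and
$$\Lambda\otimes_E^{\mathbf L}L\cong L.\tag{6}$$

Suppose that $\operatorname{repdim}A\le d-1$. Take $W$ from Lemma 7 with $r=d-3$. For any point $x$, choose a projective presentation $Q_1\xrightarrow{\partial}Q_0\to L_x\to0$ over $E$. Lemma 8 and left exactness of $\Phi$ give
$$\ker\partial\cong\Phi(\ker\theta\partial).$$
So $L_x$ has an exact resolution of length at most $r+2=d-1$ by modules in $\operatorname{add}(W\oplus E)$. Hence $L_x\in\langle W\oplus E\rangle_d$ in $\mathsf D^b(\operatorname{mod}E)$. By (6),
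$$L_x\in\big\langle\Lambda\otimes_E^{\mathbf L}(W\oplus E)\big\rangle_d$$
in $\mathsf D^b(\operatorname{mod}\Lambda)$, for every $x$. This contradicts Lemma 6. Therefore $\operatorname{repdim}A\ge d$.

### 5.3. The algebra $A'$

Ladkani [L] proved the following. If $R,S$ are finite-dimensional algebras of finite global dimension and $U$ is a finite-dimensional $S$-$R$-bimodule, then
$$\begin{pmatrix}R&0\\U&S\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}S&0\\DU&R\end{pmatrix}$$
are derived equivalent. So $A$ and $A'$ are derived equivalent. It remains to show $\operatorname{repdim}A'\le5$.

First, $\operatorname{gldim}A'\le2$. Every $A'$-module has an exact sequence
$$0\to(0,\mathfrak a\otimes_HX)\to(X,\mathfrak a\otimes_HX)\oplus(0,Y)\to(X,Y)\to0.$$
The first two terms have projective dimension at most one, because $H$ is hereditary and $\mathfrak a_H$ is projective.

Second, $\operatorname{Hom}_{A'}(DA',A')=0$. Over the diagonal copy of $H$, the algebra $A'$ is projective on both sides, so $DA'$ is injective. As $H$ is hereditary, the image of any map $DA'\to A'$ is a projective-injective $H$-module.

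There is no nonzero such module. The socle of $He_v$ is spanned by the paths from $v$ to $\tau$. If $He_v$ were injective, it would be the injective hull of the simple module at $\tau$. Its support would then contain $\sigma$, forcing $v=\sigma$. But the socle of $He_\sigma$ is not simple.

We finish with the argument for Xi's bound [X]. Let $X$ be an $A'$-module. An injective copresentation shows that $\operatorname{Hom}(DA',X)$ is the kernel of a map between projective modules over $\operatorname{End}(DA')^{\mathrm{op}}\cong A'$. It is therefore projective. So there is a map $I\to X$, with $I$ injective, which becomes bijective under $\operatorname{Hom}(DA',-)$.

Add a projective cover $P\to X$. Then $I\oplus P\to X$ is a right $\operatorname{add}(A'\oplus DA')$-approximation, and its kernel $K$ satisfies $\operatorname{Hom}(DA',K)=0$. A projective resolution of $K$ of length at most two therefore remains exact under $\operatorname{Hom}(A'\oplus DA',-)$. Auslander's lemma with $r=3$ gives $\operatorname{repdim}A'\le5$. This proves Theorem C. ∎

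## 6. What remains open

For $n\ge4$, the largest representation dimension in Loewy length $n$ lies between $2n-1$ and $(n-1)^2+1$. Its exact value is not determined here. Representation dimension is bounded in global dimension one and unbounded in global dimension at most three. The case of global dimension two is not settled here.
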